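\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\R{\mathbb R}
\newcommand\ii{\mathrm i}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\Lip{\mathrm{Lip}}
\newcommand\rsc{\rho_{\mathrm{sc}}}
\newcommand\gam{\gamma}
\newcommand\eps{\epsilon}

\title[Local eigenvalue densities]{On the local eigenvalue densities and smallest gaps of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

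\begin{abstract}
We show that the bulk correlation measures of every Wigner matrix with subgaussian entries, random sign matrices included, agree with their universal limits on every polynomially small scale. When the entries have mildly regular densities, the correlation functions converge locally uniformly, which is the strongest form of the Wigner--Dyson--Mehta conjecture. We also prove that the smallest bulk gaps are universal, with no smoothness assumption on the entries.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an $N\times N$ Wigner matrix, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). By this we mean that the entries on and above the diagonal are independent, centered and subgaussian. Those above the diagonal have a common law with $\E|W_{ab}|^2=1$, with i.i.d.\ real and imaginary parts if $\beta=2$. Those on the diagonal have a common law with positive variance. Neither law depends on~$N$.

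Write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues of $H:=W/\sqrt N$, and $\rsc(x):=\frac1{2\pi}\sqrt{4-x^2}$. The $k$-point correlation measure at an energy $E\in(-2,2)$ is defined by
\[
\int F\,d\nu_{k,N}:=\E\sum_{i_1,\dots,i_k\text{ distinct}}
F\bigl(N\rsc(E)(\lambda_{i_1}-E),\dots,N\rsc(E)(\lambda_{i_k}-E)\bigr).
\]
For the Gaussian ensembles (GOE and GUE) it has a density, which converges to an explicit continuous function $\rho_k$ depending only on $k$ and~$\beta$; see~\cite{Meh}. In particular $\rho_1\equiv1$. The Wigner--Dyson--Mehta conjecture asserts that the limit is the same for every Wigner matrix. In the sense of vague convergence this is a theorem, proved for $\beta=2$ in \cite{Joh,EPRSY,TV} in increasing generality and for both classes by Bourgade, Erd\H os, Yau and Yin~\cite{BEYY}. Landon, Sosoe and Yau~\cite{LSY} obtained a polynomial rate.

Vague convergence says nothing about scales far below the mean spacing, and it leaves two problems open. The first is whether the densities themselves converge. Tao and Vu~\cite{TV} distinguish several readings of the conjecture, of which locally uniform convergence is the strongest. For smooth Hermitian ensembles, bounded test functions are allowed in~\cite{EPRSY}, and Maltsev and Schlein~\cite{MS} proved pointwise convergence for $k=1$. Outside the ensembles with explicit formulas, we know of no pointwise result for $k\ge2$ or for $\beta=1$.

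The second problem is the size and law of the smallest gap when the entries are discrete, for instance random signs. The limit law was found by Ben Arous and Bourgade~\cite{BAB} for the GUE and by Feng, Tian and Wei~\cite{FTW} for the GOE. Bourgade~\cite{Bou} extended it to entries with smooth densities. Zhang~\cite{Zha} compared resolvents down to scale $N^{-3/2+\eps}$, and so covered Hermitian matrices whose entries have sufficiently many atoms. For real discrete entries, Nguyen, Tao and Vu~\cite{NTV} and Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} bound the probability that a given gap is less than $r/N$ by essentially $O(r)$, whereas the GOE value is of order~$r^2$.

We settle both problems in the bulk of the spectrum. Put $\Delta(x):=\prod_{a<b}|x_a-x_b|$.

\begin{theorem}\label{T:box}
Fix $k\ge1$, $E\in(-2,2)$ and $R>0$. There is $c>0$ such that, for every fixed $D>0$,
\[
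\nu_{k,N}(B)=\int_B\rho_k+O(N^{-c})\int_B\Delta^\beta
\]
uniformly over boxes $B\subset[-R,R]^k$ all of whose sides have length at least~$N^{-D}$.
\end{theorem}

\begin{theorem}\label{T:point}
Suppose in addition that $W_{11}$ and $\operatorname{Re}W_{12}$ have densities of the form $e^{-V}$, where $V\in C^1(\R)$ and $V'$ has at most polynomial growth. Then $\nu_{k,N}$ has a continuous density $\rho_{k,N}$, and uniformly for $x\in[-R,R]^k$ we have
\[
\rho_{k,N}(x)=\rho_k(x)+O(N^{-c})\,\Delta(x)^\beta .
\]
\end{theorem}

The third theorem, like the first, needs no density.

\begin{theorem}\label{T:gap}
Fix a compact interval $I\subset(-2,2)$ and $t>0$. The number of $i$ with $\lambda_i\in I$ and $\lambda_{i+1}-\lambda_i\le tN^{-(\beta+2)/(\beta+1)}$ converges in law to a Poisson variable with mean
\[
\frac{t^2}{96\pi}\int_I(4-x^2)^{3/2}\,dx\quad(\beta=1),\qquad
\frac{t^3}{144\pi^2}\int_I(4-x^2)^2\,dx\quad(\beta=2).
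\]
\end{theorem}

\begin{remark}
(a) The proof shows that $\rho_k/\Delta^\beta$ is locally bounded. So for $N^{-D}\le r\le1$ the probability of finding $k$ eigenvalues within $r/N$ of $E$ is $O(r^{k+\beta k(k-1)/2})$. This is the Gaussian order, even for discrete entries.

(b) If also $r\to0$, the cases $k=1,2$ of Theorem~\ref{T:box} give
\[
\PP\bigl(\min\nolimits_i|\lambda_i-E|\le r/N\bigr)=(2\rsc(E)+o(1))\,r .
\]
For $E=0$ this identifies, in the polynomial range, the constant in the least singular value bound of~\cite{CJMS}. For matrices without symmetry the sharp constant is due to Sah, Sahasrabudhe and Sawhney~\cite{SSS}.
\end{remark}

The plan of the proof comes from work of Fill and Hung~\cite{FH} on {\tt QuickSort}. They turn known estimates for a distribution function into estimates for its density. Decay of the characteristic function gives rough bounds on derivatives, and the Landau--Kolmogorov inequality interpolates between the two. Here the known integrated estimate is universality with error $N^{-c}$, so a derivative bound of size $N^\eps$ is enough.

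The main work is to obtain decay of a characteristic function, at all polynomial frequencies, when the entries may be discrete. We use Weyl differencing of high order. Differencing was applied to random symmetric matrices by Costello, Tao and Vu~\cite{CTV}. Its use in local limit theorems, along with low-degree expansions, is borrowed from Berkowitz~\cite{Ber} and Sah and Sawhney~\cite{SS}. The new point is that every higher derivative of an eigenvalue has large rank, because each neighboring eigenvalue contributes a direction of its own. No arithmetic information about eigenvectors is needed.

Section~\ref{S:prelim} collects the known results that we use, a form of the Landau--Kolmogorov inequality, and some rough bounds. Section~\ref{S:lip} proves the derivative bound. Theorems~\ref{T:box} and~\ref{T:point} are deduced in Section~\ref{S:fixed}, and Theorem~\ref{T:gap} in Section~\ref{S:gaps}.

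\section{Preliminaries}\label{S:prelim}

A quantity is \emph{negligible} if it is $O(N^{-D})$ for every~$D$. We write $X\prec a$, or $X=O_\prec(a)$, if $\|X\|_p=O(N^\eps a)$ for all fixed $p<\infty$ and $\eps>0$. In that case $|X|\le N^\eps a$ outside an event of negligible probability. The relation is preserved by products and by maxima of polynomially many terms. The norm $\|F\|_\Lip$ is $\sup|F|$ plus the Lipschitz constant of~$F$.

We mostly work with $Y:=NH=\sqrt N\,W$, its eigenvalues $y_i=N\lambda_i$, and orthonormal eigenvectors~$u_i$. Let $\cH_n$ be the real Euclidean space of $n\times n$ matrices in our symmetry class, with inner product $\Tr(MM')$. An orthonormal basis consists of the matrices $e_ae_a^*$ and, for $a<b$, the matrices $(e_ae_b^*+e_be_a^*)/\sqrt2$ and (if $\beta=2$) $\ii(e_ae_b^*-e_be_a^*)/\sqrt2$. The coordinates $w_e$ of $W$ in this basis are independent, and we put $\partial_e:=\partial/\partial w_e$. The off-diagonal coordinates have variance $2/\beta$, so there are $c_0,t_0>0$ such that they satisfy
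\begin{equation}\label{cf}
|\E e^{\ii tw_e}|\le e^{-c_0^2t^2/2},\qquad |t|\le t_0 .
\end{equation}
Let $W^{\mathrm G}$ be an independent GOE or GUE matrix, with i.i.d.\ $N(0,2/\beta)$ coordinates, and set $W_t:=e^{-t/2}W+(1-e^{-t})^{1/2}W^{\mathrm G}$.

\subsection{Known results}
Define
\[
\cM=\cM(W):=1+\sup_{x\in\R}\max_{a,b}\bigl|(H-x-\ii/N)^{-1}_{ab}\bigr|\le N+1 .
\]
Taking imaginary parts of the diagonal entries gives
\begin{equation}\label{deloc}
\|u_i\|_\infty^2\le\cM/N,\qquad \#\{i:|y_i-x|\le1\}\le2\cM\quad(x\in\R).
\end{equation}
A \emph{bulk index} is one in $[\kappa N,(1-\kappa)N]$, for a fixed $\kappa>0$.

\begin{proposition}\label{P:known}
\textup{(a)} \textup{(Local law and rigidity \cite{EYY,BK}.)} We have $\cM\prec1$. For bulk indices, $y_i-Nq_i\prec1$, where $q_i$ is the $(i/N)$-quantile of~$\rsc$. Both statements also hold for $W_t$, uniformly in~$t$.

\textup{(b)} \textup{(Universality with a rate \cite{LSY}; see also \cite[Corollary~2.6]{EKS}.)} For every $F\in C_c^\infty(\R^k)$ there is $c>0$ with $\int F\,d\nu_{k,N}=\int F\rho_k+O(N^{-c})$.

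\textup{(c)} \textup{(Relaxation of gaps \cite{Bou}.)} For $t=N^{-3/4}$, the eigenvalues $y_i$ of $\sqrt N\,W_t$ and $y_i'$ of $\sqrt N\,W^{\mathrm G}$ can be coupled so that $(y_{i+1}-y_i)-(y'_{i+1}-y'_i)\prec N^{-1/4}$ for bulk indices.

\textup{(d)} \textup{(Gaussian small gaps \cite{BAB,FTW,Bou}.)} Theorem~\ref{T:gap} holds for $W^{\mathrm G}$. Moreover, for $W^{\mathrm G}$ and fixed $p$, the expected number of $p$-tuples of disjoint pairs $i<j$ with $\lambda_i\in I$ and $\lambda_j-\lambda_i\le tN^{-(\beta+2)/(\beta+1)}$ is bounded in~$N$.
\end{proposition}

The last bound comes from the Hadamard--Fischer inequality for $\beta=2$, as in~\cite{BAB}, and from the factorial moment computation of~\cite{FTW} for $\beta=1$. Some of these sources normalize $H$ by a further factor $1+O(1/N)$, which does not affect the statements.

\subsection{Landau--Kolmogorov inequality}
We need a weighted version in which the lower norm has negative order. On at least half of any cube $Q\subset\R^k$ of side $r\le1$, all the differences $|x_a-x_b|$ exceed $r/(2k^2)$. Hence
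\begin{equation}\label{vdm}
\int_Q\Delta^\beta\ge c_k\,r^{k^2}.
\end{equation}

\begin{lemma}\label{L:LK}
Let $s\ge1$ be an integer, $q:=s+k^2$, and $0<M_0\le M_1$. Suppose that $g$ has Lipschitz constant at most $M_1$ on $[-R-1,R+1]^k$, and that $|\int Fg\Delta^\beta|\le M_0\|F\|_{C^s}$ for all smooth $F$ supported in that cube. Then
\[
\sup_{[-R,R]^k}|g|\le C_{k,s}\,M_0^{1/(q+1)}M_1^{q/(q+1)} .
\]
\end{lemma}

\begin{proof}
Test against a nonnegative bump of radius $r\le1$ centered at~$x$. By~\eqref{vdm}, $|g(x)|\le C(M_1r+M_0r^{-q})$. Take $r=(M_0/M_1)^{1/(q+1)}$.
\end{proof}

\subsection{Derivatives of local statistics}
Let $N^{-1/2}\le\gam\le1$ and put
\[
\tau:=\gam^{-1}N^{-1/2}.
\]
A \emph{$\gam$-bump} is a smooth function $f$, supported in an interval of length $O(\gam)$, with $f^{(j)}=O(\gam^{-j})$ for each $j\ge0$. Consider boundedly many quantities $\Tr f(Y)$ and $z^*f(Y)z'$, where each $f$ is a $\gam$-bump and $z,z'$ are standard Gaussian vectors independent of the matrix. A \emph{local statistic} is a fixed smooth function of such quantities, all of whose derivatives have at most polynomial growth.

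\begin{lemma}\label{L:der}
Let $\Theta$ be a local statistic. Let $W'$ be independent of the Gaussian vectors, and obtained from $W$ or $W_t$ by changing boundedly many coordinates by amounts $O_\prec(1)$. Then for fixed $q\ge0$ we have
\[
\partial_{e_1}\cdots\partial_{e_q}\Theta(W')\prec\tau^q .
\]
\end{lemma}

\begin{proof}
By the resolvent identity, the change at most doubles $\cM$ outside an event of negligible probability. So $\cM(W')\prec1$. By the chain rule it suffices to treat $\Tr f(Y)$ and $z^*f(Y)z'$.

Let $V_j$ be $\sqrt N$ times the basis matrix with index~$e_j$. The Daleckii--Krein formula expresses $\partial_{e_1}\cdots\partial_{e_q}f(Y)$ as the sum, over the orderings of $V_1,\dots,V_q$, of
\[
\sum_{i_0,\dots,i_q}f[y_{i_0},\dots,y_{i_q}]\;u_{i_0}\,(u_{i_0}^*V_1u_{i_1})\cdots(u_{i_{q-1}}^*V_qu_{i_q})\,u_{i_q}^*,
\]
where the brackets denote a divided difference. If $x$ lies in the support of $f$, then
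\[
|f[t_0,\dots,t_q]|\le C\gam\prod_{j=0}^q(\gam+|t_j-x|)^{-1}.
\]
Indeed, call $t_j$ far if its distance from the interval supporting $f$ exceeds~$\gam$. The divided difference equals that of $f/\prod_{\text{far}}(\cdot-t_j)$ at the remaining points (or zero if there are none), and the mean value theorem applies.

By~\eqref{deloc} we have $u_i^*V_ju_{i'}\prec N^{-1/2}$ and $\sum_i(\gam+|y_i-x|)^{-1}\prec\gam^{-1}$. Also $z^*u_i\prec1$, by independence. The lemma follows.
\end{proof}

For a function $F$ of independent variables, let $\E_B$ denote averaging over the variables indexed by $B$, and let $\nabla_e:=1-\E_{\{e\}}$. Burkholder's inequality for the Doob martingale gives
\begin{equation}\label{burk}
\|F-\E_BF\|_p\le C_p\,|B|^{1/2}\max_{e\in B}\|\nabla_eF\|_p,\qquad p\ge2 .
\end{equation}
For distinct $e_1,\dots,e_q$, the fundamental theorem of calculus writes $\nabla_{e_1}\cdots\nabla_{e_q}F$ as an average of mixed derivatives at intermediate points, multiplied by $q$ increments. We shall use this to apply Lemma~\ref{L:der} to differences.

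\subsection{Two rough bounds}
The first is an overcrowding estimate of a familiar type; compare \cite{ESY,Ngu}.

\begin{lemma}\label{L:crowd}
Fix $K\ge1$. For $x\in\R$ and $N^{-1/4}\le r\le1$, the probability that $[x-r,x+r]$ contains more than $K$ of the $y_i$ is $O(Nr^K)$.
\end{lemma}

\begin{proof}
On this event $|(Y-x-\ii r)^{-1}_{aa}|\ge1/(2rN)$ for some~$a$. By interlacing, the minor of $Y$ that omits index $a$ has $K$ eigenvalues in the interval. Let $v_1,\dots,v_K$ be orthonormal eigenvectors for them, chosen as a function of the minor. Let $\mathbf w$ be column $a$ of $W$ without its diagonal entry. The imaginary part of the Schur complement formula gives
\[
2rN\ge\frac N{2r}\sum_{l=1}^K|v_l^*\mathbf w|^2 .
\]
So $\xi:=(\operatorname{Re}v_l^*\mathbf w)_{l\le K}$ has norm at most~$2r$.

Condition on the minor. Outside an event of negligible probability, $\|v_l\|_\infty\le N^{-1/3}$ for all~$l$. Then for $|t|\le1/r$ we have $t\cdot\xi=\sum_ea_ew_e$ with $\sum a_e^2=|t|^2/2$ and $\max|a_e|\le t_0$. Esseen's inequality and~\eqref{cf} give
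\[
\PP(|\xi|\le2r)\le Cr^K\int_{|t|\le1/r}|\E e^{\ii t\cdot\xi}|\,dt=O(r^K).
\]
Now sum over~$a$.
\end{proof}

\begin{lemma}\label{L:dens}
Let $1\le k\le n$ and $0<\eta\le1$. Let $\varrho$ be a real $C^1$ function on $\cH_n$ for which
\[
\varrho^*(M):=\sup_{|M'-M|\le k\eta}\bigl(|\varrho(M')|+\eta|\nabla\varrho(M')|\bigr)
\]
is integrable. Then the $k$-point correlation measure of the unscaled eigenvalues under $\varrho(M)\,dM$ has a density $g\Delta^\beta$ with
\[
\|g\|_\Lip\le C_k(n/\eta)^{C_k}\int\varrho^*,
\]
where $C_k$ depends only on~$k$.
\end{lemma}

\begin{proof}
Weyl's integration formula reads $dM=c_n\Delta(\lambda)^\beta\,d\lambda\,dU$. For $y\in\R^{n-k}$ put $P_y(t):=\prod_l(t-y_l)$. Then
\[
g(x)=\frac{c_n\,n!}{(n-k)!}\iint\prod_{a=1}^k|P_y(x_a)|^\beta\,\Delta(y)^\beta\varrho\bigl(U\diag(x,y)U^*\bigr)\,dy\,dU .
\]
Fix $x,y,U$, and let $p_a$ be the maximum of $|P_y|$ on $[x_a-\eta,x_a+\eta]$. Markov's inequality for polynomials gives $|P_y'|\le n^2p_a/\eta$ on that interval. Hence the integrand and its gradient in $x$ (which exists almost everywhere) are bounded by
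\[
C_kn^2\eta^{-1}\prod_ap_a^\beta\,\Delta(y)^\beta\varrho^*\bigl(U\diag(x',y)U^*\bigr)
\]
for every $x'$ with $\|x'-x\|_\infty\le\eta$. These $x'$ include a cube of side $\eta/(2n^2)$ on which $|P_y(x'_a)|\ge p_a/2$ for all~$a$. Average over that cube with weight $\Delta(x')^\beta$ and use~\eqref{vdm}. We obtain the bound
\[
C_k(n/\eta)^{C_k}\int_{\R^k}\Delta(x',y)^\beta\varrho^*\bigl(U\diag(x',y)U^*\bigr)\,dx',
\]
which does not depend on~$x$. Integrate over $y$ and~$U$.
\end{proof}

\section{Lipschitz Bound on the Correlation Measures}\label{S:lip}

Individual eigenvalues are not smooth functions of $W$ near a collision. We therefore encode each group of nearby eigenvalues in a small matrix that does depend smoothly on~$W$.

Fix $\kappa>0$, $\delta\in(0,1]$ and $D\ge1$, and put
\[
\cI:=[-(2-\kappa)N,(2-\kappa)N],\qquad m:=\lceil4D\rceil,\qquad \gam:=N^{-\delta/(m(2m+3))}.
\]
Take boundedly many disjoint open intervals $I_s$ meeting $\cI$, with centers $c_s$ and lengths between $20\gam$ and $O(\gam)$, and take bounded integers $n_s\ge1$. Let $f_s$ be a $\gam$-bump supported in $I_s$ and equal to $1$ at distance at least $\gam$ from its complement. Let $h$ be a sum of nonnegative $\gam$-bumps, one for each endpoint, equal to $1$ within $2\gam$ of that endpoint and vanishing beyond distance~$3\gam$. If $\Tr h(Y)<1$, then $f_s(Y)$ is the spectral projection for~$I_s$.

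Let $\chi_0\in[0,1]$ be a local statistic, built from traces only, that vanishes unless $\Tr h(Y)\le\frac12$ and $|\Tr f_s(Y)-n_s|\le\frac12$ for all~$s$. Let the $Z_s$ be independent $N\times n_s$ standard Gaussian matrices, real or complex according to~$\beta$, and write $Z=(Z_s)$. Fix $\iota\in C_c^\infty(\R)$ with $\iota(t)=t^{-1/2}$ on $[\frac13,3]$, and define
\[
S_s:=Z_s^*f_s(Y)Z_s,\qquad
A_s:=\iota(S_s)\,Z_s^*\,\frac{Y-c_s}{\gam}f_s(Y)\,Z_s\,\iota(S_s),\qquad
\chi:=\chi_0\prod_s\upsilon_s(S_s).
\]
Here $\upsilon_s\ge0$ is smooth, is supported on matrices with spectrum in $[\frac12,2]$, and has mean $1$ under the Wishart law that $S_s$ has when $f_s(Y)$ is a projection of rank~$n_s$.

Thus $\chi$ and the entries of the $A_s$ are local statistics, and $\E[\chi\mid W]=\chi_0$. Where $\chi\ne0$, the matrix $f_s(Y)Z_sS_s^{-1/2}$ is an isometry onto the range of $f_s(Y)$. There the eigenvalues of $c_s+\gam A_s$ are exactly those of $Y$ in~$I_s$.

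\begin{lemma}\label{L:key}
For $\Xi_s\in\cH_{n_s}$, put $\phi:=\sum_s\Tr(\Xi_sA_s)$ and $\Lambda:=\max_s\|\Xi_s\|_{\mathrm{op}}$. Then $\E[\chi e^{\ii\phi}]$ is negligible, uniformly for $N^\delta\le\Lambda\le N^D$.
\end{lemma}

Before proving Lemma~\ref{L:key}, we derive from it the bound on which all three theorems rest. Put $\Delta_*(x):=\prod_{a<b}\min(|x_a-x_b|,1)$.

\begin{proposition}\label{P:lip}
Fix $k\ge1$ and $\kappa,\eps,D_0>0$. For large $N$ there is $g_N:\R^k\to\R$ with $\|g_N\|_\Lip\le N^\eps$ such that every Lipschitz $F$ vanishing outside $\cI^k$ satisfies
\[
\Bigl|\,\E\sum_{i_1,\dots,i_k\textup{ distinct}}F(y_{i_1},\dots,y_{i_k})-\int Fg_N\Delta_*^\beta\Bigr|\le N^{-D_0}\|F\|_\Lip .
\]
\end{proposition}

\begin{proof}
Take $D:=D_0+2k+5$, and let $\delta\le\eps/3$ be small; it is chosen at the end. It is enough to treat $F$ supported in a cube $Q=x^0+[-\gam,\gam]^k$ with $x^0\in\cI^k$, and to obtain there Lipschitz norm $O(N^{\eps/2})$ and error $O(N^{1-D})\|F\|_\Lip$. The local functions are then joined by a partition of unity with $O(N^{2k})$ members, bounded overlap, and Lipschitz norms $O(1/\gam)$.

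Let $d(y):=\min_a|y-x^0_a|$. By Lemma~\ref{L:crowd} there is a fixed $K$ such that, with probability $1-O(N^{-D-k})$, at most $K$ eigenvalues have $d(y_i)\le\sqrt\gam$. For $1\le j\le K+1$, take as intervals the components of $\{d<10j\gam\}$, and let $h_j$ and $f_{j,s}$ be the functions attached to them. Fix a smooth $\theta:\R\to[0,1]$ supported in $[-\frac12,\frac12]$ with $\theta(0)=1$. For $0\le n_s\le K$ set
\[
\chi_{j,\mathbf n}:=\theta(\Tr h_j(Y))\prod_{j'<j}\bigl(1-\theta(\Tr h_{j'}(Y))\bigr)\prod_s\theta(\Tr f_{j,s}(Y)-n_s).
\]
The sum of these weights lies in $[0,1]$. It equals $1$ on the event just described, because the $h_j$ have disjoint supports and so one of the traces $\Tr h_j(Y)$ vanishes. We may therefore insert a single weight $\chi_0=\chi_{j,\mathbf n}$ in the expectation.

Let $k_s\ge1$ be the number of $a$ with $x_a^0\in I_s$. We may assume $n_s\ge k_s$ for all $s$, since otherwise the weighted sum vanishes. Where $\chi\ne0$, the sum of $F$ equals $G(A)$, where $A=(A_s)$ and $G$ is obtained by letting the $a$th argument of $F$ run over the eigenvalues of $c_s+\gam A_s$ for the $s$ with $x^0_a\in I_s$, without repeating an index. Eigenvalues are Lipschitz functions of a matrix, so $\|G\|_\Lip=O(\|F\|_\Lip)$. The weighted expectation is $\int G\,d\mu$, where $\mu:=\E[\chi;\,A\in\cdot\,]$ has mass at most $1$ and bounded support.

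Let $\vartheta=\prod_s\vartheta_s$, where $\vartheta_s$ is a real Schwartz function on $\cH_{n_s}$ whose Fourier transform has compact support and equals $1$ on $\{\|\Xi_s\|_{\mathrm{op}}\le1\}$. Write $\vartheta^\eta$ for its dilation to scale $\eta$ with integral~$1$. Put $\eta:=N^{-\delta}$ and $\eta':=N^{1-D}$.

Replacing $\mu$ by $\mu*\vartheta^{\eta'}$ changes $\int G\,d\mu$ by $O(\eta')\|F\|_\Lip$. The Fourier transform of $\mu*\vartheta^{\eta'}-\mu*\vartheta^\eta$ is supported in $N^\delta\le\Lambda\le N^D$, so by Lemma~\ref{L:key} this difference is uniformly negligible. It is also negligible in $L^1$, because $\vartheta$ decays rapidly. What remains is
\[
\E\Bigl[\chi\int G(M)\,\vartheta^\eta(M-A)\,dM\Bigr].
\]

Apply Lemma~\ref{L:dens} in each factor, with $\varrho=\vartheta_s^\eta(\cdot-A_s)$; by scaling, $\int\varrho^*=O(1)$. The inner integral becomes
\[
\int F(x)\prod_sg_s(x^{(s)})\,\Delta(x^{(s)})^\beta\,dx,\qquad \|g_s\|_\Lip=O\bigl((\eta\gam)^{-C_k}\bigr),
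\]
where $x^{(s)}$ lists the coordinates assigned to~$I_s$. On $Q$, coordinates assigned to the same interval differ by less than $1$, and the others differ by at least~$\gam$. So, after division by $\Delta_*^\beta$, the density has Lipschitz norm $O((\eta\gam)^{-C_k'})=O(N^{2\delta C_k'})$. The implied constant depends on $K$, but the exponent $C'_k$ depends only on~$k$. Choose $\delta\le\eps/(4C_k')$ and take the expectation with weight~$\chi$.
\end{proof}

We return to Lemma~\ref{L:key}. Its proof uses two further lemmas. The first finds many directions in which the $m$th derivative $d^m\phi$ with respect to $W$ is nearly diagonal. Call $(W,Z)$ \emph{regular} if $\Tr h(Y)<1$ and, for all $s$, $|\Tr f_s(Y)-n_s|<1$ and the spectrum of $S_s$ lies in $(\frac13,3)$.

\begin{lemma}\label{L:rank}
Fix $L\ge1$. On the regular event, less an event of negligible probability, there are $V_{i,l}\in\cH_N$ \textup{(}$i\le m$, $l\le L$\textup{)}, determined by $(W,Z)$ and with coordinates $O_\prec(1/N)$, such that
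\[
d^m\phi(W)[V_{1,l_1},\dots,V_{m,l_m}]
=\Lambda N^{m/2}\gam^{m-2}\bigl(d_{l_1}\mathbf 1\{l_1=\dots=l_m\}+O_\prec(\gam^2)\bigr),
\]
where $|d_l|\ge2^{2-m}$.
\end{lemma}

\begin{proof}
Choose $s$ and a unit vector $\tilde a$ with $\tilde a^*\Xi_s\tilde a=\pm\Lambda$. Put $P:=f_s(Y)$ and $a:=PZ_sS_s^{-1/2}\tilde a$, which is a unit vector. By rigidity, outside an event of negligible probability the interval $c_s+\gam^{-1}[1,2]$ contains at least $c/\gam$ eigenvalues. Only boundedly many of them lie in the closure of $\bigcup_{s'}I_{s'}$. Choose $L$ of the others, say $c_s+\mu_l/\gam$, with orthonormal eigenvectors~$v_l$. Set
\[
V_{1,l}=V_{2,l}:=av_l^*+v_la^*,\qquad V_{i,l}:=v_lv_l^*\quad(i\ge3).
\]
The bound on the coordinates follows from~\eqref{deloc}.

These matrices act in the $Y$-invariant space $\mathcal V:=\operatorname{ran}P\oplus\operatorname{span}(v_1,\dots,v_L)$. A small perturbation acting in $\mathcal V$ does not change $A_{s'}$ for $s'\ne s$. Under such perturbations $A_s=\gam^{-2}\mathcal A(M)$, where $M:=\gam(Y-c_s)|_{\mathcal V}$ and
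\[
\mathcal A(M):=(Z_s^*\Pi Z_s)^{-1/2}\,Z_s^*\Pi M\Pi Z_s\,(Z_s^*\Pi Z_s)^{-1/2},
\]
with $\Pi$ the spectral projection of $M$ for $[-\frac12,\frac12]$. Moving $W$ by $V$ moves $M$ by $\gam\sqrt N\,V$. This accounts for the factor $N^{m/2}\gam^{m-2}$.

The unperturbed $M$ is within $O(\gam^2)$ of $M_0:=0\oplus\diag(\mu_1,\dots,\mu_L)$. Along the segment joining them, $\Pi=P$ and the spectrum stays away from $\pm\frac12$. The projection of $Z_s$ to $\mathcal V$ is $O_\prec(1)$. So $d^{m+1}\mathcal A\prec1$ on the segment, and we may evaluate $d^m\mathcal A$ at $M_0$ at a cost $O_\prec(\gam^2)$.

Consider $M_0+\sum_lt_l(av_l^*+v_la^*)+\sum_lr_lv_lv_l^*$ for small real $t$ and~$r$. It annihilates the orthogonal complement of $a$ in $\operatorname{ran}P$. Its only other eigenvalue near zero is $-\sum_lt_l^2/(\mu_l+r_l)+O(|t|^3)$, with eigenvector $a+O(|t|)$. Since $S_s^{-1/2}Z_s^*a=\tilde a$, at this matrix we have
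\[
\Tr(\Xi_s\mathcal A)=\mp\Lambda\sum_l\frac{t_l^2}{\mu_l+r_l}+O(|t|^3).
\]
Differentiate at the origin in $t_{l_1},t_{l_2},r_{l_3},\dots,r_{l_m}$. The result is zero unless all the indices equal some $l$, and then its modulus is $2\,(m-2)!\,\mu_l^{1-m}\Lambda$.
\end{proof}

The second lemma shows that such directions force cancellation. Let $B_1,\dots,B_m$ be disjoint sets of size $b$, and let $J$ be a subset of their union of bounded size. For $e\in J$ let $\zeta_e$ be a number with $|\zeta_e|\le\sqrt b$. Let the other $\zeta_e$ be independent, each distributed as the difference of two independent copies of an off-diagonal coordinate. Write $\zeta^i:=(\zeta_e)_{e\in B_i}$.

\begin{lemma}\label{L:multi}
Let $T$ be a real multilinear form on $\R^{B_1}\times\dots\times\R^{B_m}$ whose coefficients have modulus at most $\gam b^{(1-m)/2}$. Suppose that there are $p_{i,l}\in\R^{B_i\setminus J}$ \textup{(}$i\le m$, $l\le L$\textup{)} with $\sum_l|p_{i,l}|^2\le1$, such that $|T(p_{1,l_1},\dots,p_{m,l_m})|$ is at least $\gam^{-1/2}$ if $l_1=\dots=l_m$ and at most $\gam^{1/2}$ otherwise. Then
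\[
\E e^{\ii T(\zeta^1,\dots,\zeta^m)}=O(\gam^{L/(4m)}).
\]
\end{lemma}

\begin{proof}
Let the $g^i$ be independent standard Gaussian vectors in $\R^{B_i\setminus J}$. Write $T=\sum_{e\in B_1}a_e\zeta_e$. Applying~\eqref{burk} in each of the other $m-1$ slots gives $\|a_e\|_p=O(\gam)$ for every~$p$. So $\max|a_e|\le t_0$ outside an event of negligible probability. By~\eqref{cf}, up to a negligible error,
\[
|\E e^{\ii T(\zeta^1,\dots,\zeta^m)}|\le\E\exp\Bigl(-\frac{c_0^2}2\sum_{e\in B_1\setminus J}a_e^2\Bigr)=\E e^{\ii T(c_0g^1,\zeta^2,\dots,\zeta^m)}.
\]
Repeating this in slots $2,\dots,m$, we reach the bound $\E\exp(\ii c_0^mT(g^1,\dots,g^m))$.

Integrating out one Gaussian vector shows that this expectation can only increase when the covariance of that vector is decreased. We may thus replace each $g^i$ in turn by $\sum_lG_{i,l}\,p_{i,l}$, where the $G_{i,l}$ are independent standard normal variables. Integrating out the $G_{1,l}$ then leaves
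\[
\E\exp\Bigl(-\frac{c_0^{2m}}2\sum_l\tilde a_l^2\Bigr),\qquad
|\tilde a_l|\ge\gam^{-1/2}\prod_{i\ge2}|G_{i,l}|-L^m\gam^{1/2}\max_{i\ge2,\,l'}|G_{i,l'}|^{m-1}.
\]
The subtracted term is at most $1$ outside an event of negligible probability. Except with probability $(m\gam^{1/(4m)})^L$, some $l$ has $|G_{i,l}|\ge\gam^{1/(4m)}$ for all $i\ge2$. Then $|\tilde a_l|\ge\gam^{-1/4}-1$, and the exponential is negligible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:key}]
Put $b:=\lceil N\gam^{-2}\Lambda^{-2/m}\rceil$ and $\sigma:=\tau\sqrt b$. Since $\gam^{-(2m+3)}\le\Lambda^{1/m}\le N^{1/4}$, we have
\begin{equation}\label{par}
\Lambda\sigma^m\asymp\gam^{-2m},\qquad \sigma=O(\gam^{2m+1}),\qquad b^{-1/2}\le\gam^{2m+3},\qquad b=o(N).
\end{equation}
By Lemma~\ref{L:der}, derivatives of order $q$ are $O_\prec(\tau^q)$ for $\chi$ and $O_\prec(\Lambda\tau^q)$ for~$\phi$.

\emph{Step 1: differencing.}
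Independently of $(W,Z)$, choose uniformly random disjoint sets $B_1,\dots,B_m$ of off-diagonal indices, each of size $b$, and let $B$ be their union. Let $\cF$ be generated by $W$, $Z$ and these sets. For $e\in B$ take two fresh copies $w_e^0,w_e^1$ of $w_e$, and put $\zeta_e:=w_e^0-w_e^1$.

For $\omega\in\{0,1\}^m$, form $W^\omega$ from $W$ by replacing $w_e$ with $w_e^{\omega_i}$ for all $i$ and all $e\in B_i$. Given $Z$ and the sets, $W^\omega$ has the law of~$W$. Apply the Cauchy--Schwarz inequality $m$ times conditionally on $\cF$, once for each $B_i$, and then apply Jensen's inequality. This gives
\begin{equation}\label{cs}
|\E\chi e^{\ii\phi}|^{2^m}\le\E\,Xe^{\ii\Phi},\qquad
X:=\prod_\omega\chi(W^\omega),\quad \Phi:=\sum_\omega(-1)^{|\omega|}\phi(W^\omega).
\end{equation}

A function of $W$ and the same function of $W^\omega$ have the same average over the coordinates in~$B$. Hence~\eqref{burk} and Lemma~\ref{L:der} show that, for a local statistic $\Theta$ and a derivative $\partial$ of order $q\ge0$,
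\begin{equation}\label{move}
\partial\Theta(W^\omega)-\partial\Theta(W)\prec\sigma\tau^q .
\end{equation}

\emph{Step 2: the phase is nearly multilinear.}
For $\mathbf e=(e_1,\dots,e_m)$ write $\partial_{\mathbf e}:=\partial_{e_1}\cdots\partial_{e_m}$, and define
\[
T:=\sum_{\mathbf e\in B_1\times\dots\times B_m}\partial_{\mathbf e}\phi(W)\,\zeta_{e_1}\cdots\zeta_{e_m},\qquad \psi:=\Phi-T .
\]
The coefficients of $T$ are $\cF$-measurable. From now on $\nabla_e$ refers to the pair $(w_e^0,w_e^1)$.

Exchanging the two copies on $B_i$ changes the sign of $\psi$, so $\E_{B_i}\psi=0$ for every~$i$. Thus $m$ applications of~\eqref{burk}, with the sets held fixed, give
\[
\|\psi\|_p\le Cb^{m/2}\max_{\mathbf e}\|\nabla_{e_1}\cdots\nabla_{e_m}\psi\|_p .
\]
The coordinates are centered, so Taylor's formula and Lemma~\ref{L:der} yield
\[
\nabla_{e_1}\cdots\nabla_{e_m}\phi(W^\omega)=\partial_{\mathbf e}\phi(W^\omega)\prod_iw_{e_i}^{\omega_i}+O_\prec(\Lambda\tau^{m+1}).
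\]
By~\eqref{move} we may replace $W^\omega$ by $W$ on the right, at a cost $O_\prec(\Lambda\sigma\tau^m)$. The alternating sum of the main terms is then $\partial_{\mathbf e}\phi(W)\prod_i\zeta_{e_i}$, which equals $\nabla_{e_1}\cdots\nabla_{e_m}T$. Therefore
\begin{equation}\label{psi}
\psi\prec\Lambda\sigma^{m+1}=O(\gam).
\end{equation}

\emph{Step 3: the multilinear form has large rank.}
Fix $L$ and~$q$. We claim that there is $\cE\in\cF$, with $\PP(\{X\ne0\}\setminus\cE)$ negligible, on which $T$ satisfies the hypotheses of Lemma~\ref{L:multi} for every $J\subset B$ with $|J|<q$.

Apply~\eqref{move} to $\Tr h(Y)$, $\Tr f_s(Y)$ and~$S_s$. It shows that, outside an event of negligible probability, $X\neq0$ implies that $(W,Z)$ is regular. So the matrices of Lemma~\ref{L:rank} are available. The coefficients of $T$ are $O_\prec(\Lambda\tau^m)$, which is $O_\prec(\gam^3b^{(1-m)/2})$ by~\eqref{par}.

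Put $\alpha:=\gam^{1/m}N/\sqrt b$, and let $p_{i,l}$ consist of the coordinates of $\alpha V_{i,l}$ indexed by $B_i\setminus J$. Then $|p_{i,l}|^2\prec\gam^{2/m}$. For given $l_1,\dots,l_m$ set
\[
t(\mathbf e):=\partial_{\mathbf e}\phi(W)\prod_i(V_{i,l_i})_{e_i},\qquad
t_*:=\max_{\mathbf e}|t(\mathbf e)|\prec\Lambda\tau^mN^{-m},
\]
where $\mathbf e$ now ranges over all $m$-tuples of indices. The sum of $t$ over all tuples is the derivative in Lemma~\ref{L:rank}, and $t$ is independent of the sets~$B_i$.

The sets can be produced by $mb$ independent uniform draws, conditioned on being distinct. That event has probability tending to $1$, because $b=o(N)$. Changing one draw changes the average of $t$ over $B_1\times\dots\times B_m$ by at most $2t_*/b$. By the bounded differences inequality, this average is within $t_*O_\prec(b^{-1/2})$ of the average over all off-diagonal tuples. Deleting $J$ and including the diagonal indices cost a further $O(t_*/b)$. Hence
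\[
T(p_{1,l_1},\dots,p_{m,l_m})
=\Bigl(\frac{\alpha b}{\dim\cH_N}\Bigr)^m d^m\phi(W)[V_{1,l_1},\dots,V_{m,l_m}]
+O_\prec(\gam\Lambda\sigma^mb^{-1/2}).
\]
By~\eqref{par} the error is $O_\prec(\gam^4)$, and
\[
\Bigl(\frac{\alpha b}{\dim\cH_N}\Bigr)^m\Lambda N^{m/2}\gam^{m-2}\asymp\gam^{2m-1}\Lambda\sigma^m\asymp\gam^{-1}.
\]
So, up to errors $O_\prec(\gam)$, the diagonal values have modulus at least $c/\gam$ and the other values vanish. Since $\gam$ is a fixed negative power of $N$, the claim follows.

\emph{Step 4: removal of the amplitude.}
Fix $D'>0$. By~\eqref{psi} there is a fixed $j_0$ such that
\[
\Psi:=X\sum_{j<j_0}(\ii\psi)^j/j!
\]
satisfies $\|Xe^{\ii\psi}-\Psi\|_1=O(N^{-D'})$ and $\|\Psi\|_2=O(1)$. Let $\Psi=\sum_{J\subset B}\Psi_J$ be its orthogonal (Hoeffding) decomposition given~$\cF$. Thus $\Psi_J$ depends only on $\cF$ and the pairs indexed by~$J$.

Consider a derivative of $\psi$ of order $q'\ge0$ in the fresh variables, at a point where boundedly many of them have been changed by $O_\prec(1)$. It is $O_\prec(N^{D+m}\tau^{q'})$. For $\Phi$ this is Lemma~\ref{L:der}; for $T$ it follows from the triangle inequality, since the derivative vanishes when $q'>m$. The Leibniz rule now gives
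\[
\sum_{|J|\ge q}\|\Psi_J\|_2^2\le\sum_{|J|=q}\Bigl\|\prod_{e\in J}\nabla_e\,\Psi\Bigr\|_2^2\prec N^{2(D+m)j_0}\sigma^{2q}.
\]
Choose $q$ so that this is $O(N^{-2D'})$. Then choose $L$ so that $N^q\gam^{L/(4m)}\le N^{-D'}$, and take $\cE$ from Step~3.

For $|J|<q$, condition on $\cF$ and the pairs indexed by~$J$. The event $\max_{e\in J}|\zeta_e|>\sqrt b$ has negligible probability, so Lemma~\ref{L:multi} gives $\E[\mathbf 1_\cE\Psi_Je^{\ii T}]=O(\gam^{L/(4m)})$. There are $O(N^q)$ such sets~$J$. Since $X$ is bounded and $Xe^{\ii\Phi}=Xe^{\ii\psi}e^{\ii T}$, we conclude that $\E Xe^{\ii\Phi}=O(N^{-D'})$. As $D'$ was arbitrary, \eqref{cs} finishes the proof.
\end{proof}

\section{Asymptotics at a Fixed Energy}\label{S:fixed}

\subsection{Small boxes}
We now interpolate between Propositions~\ref{P:known}(b) and~\ref{P:lip}.

\begin{proof}[Proof of Theorem~\ref{T:box}]
Let $Q:=[-R-2,R+2]^k$, and consider the Fr\'echet space of smooth functions supported in~$Q$. The sets
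\[
\Bigl\{F:\Bigl|\int F\,d\nu_{k,N}-\int F\rho_k\Bigr|\le jN^{-1/j}\text{ for all }N\Bigr\},\qquad j=1,2,\dots,
\]
are closed, convex and symmetric. By Proposition~\ref{P:known}(b) they cover the space. Baire's theorem therefore provides $s\ge1$ and $c_1\in(0,1]$ such that
\begin{equation}\label{weak}
\Bigl|\int F\,d\nu_{k,N}-\int F\rho_k\Bigr|\le CN^{-c_1}\|F\|_{C^s}.
\end{equation}

Put $q:=s+k^2$, $\eps:=c_1/(2q)$ and $c:=c_1/(2q+2)$, and let $D_0\ge1$. The ratio $\Delta_*/\Delta$ is bounded and Lipschitz. So, after rescaling, Proposition~\ref{P:lip} gives functions $g_N$ on $Q$ with $\|g_N\|_\Lip=O(N^\eps)$ and
\begin{equation}\label{approx}
\Bigl|\int F\,d\nu_{k,N}-\int Fg_N\Delta^\beta\Bigr|\le CN^{-D_0}\|F\|_\Lip
\end{equation}
for $F$ supported in~$Q$.

For $N\le N'\le2N$, apply Lemma~\ref{L:LK} to $g_N-g_{N'}$. By~\eqref{weak} and~\eqref{approx} we may take $M_0=CN^{-c_1}$ and $M_1=CN^\eps$. Thus $g_N-g_{N'}=O(N^{-c})$ on $[-R-1,R+1]^k$. Summing over dyadic ranges, we find a continuous $g_\infty$ with
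\begin{equation}\label{limit}
g_N=g_\infty+O(N^{-c})\quad\text{on }[-R-1,R+1]^k .
\end{equation}
By~\eqref{weak} and~\eqref{approx}, $\rho_k=g_\infty\Delta^\beta$ there.

Finally, let $D_1:=Dk^2+1$ and $D_0:=2D_1$. Bound $\mathbf 1_B$ above and below by $[0,1]$-valued functions with Lipschitz norm $O(N^{D_1})$ that agree with it outside the $N^{-D_1}$-neighborhood of~$\partial B$. Then \eqref{approx} and~\eqref{limit} give the assertion with an additional error $O(N^{-D_1})$. By~\eqref{vdm}, this error is $O(N^{-1})\int_B\Delta^\beta$.
\end{proof}

\subsection{Pointwise convergence}
Since $D_0$ in~\eqref{approx} is arbitrary, any polynomial bound on the derivative of the true density will now suffice.

\begin{proof}[Proof of Theorem~\ref{T:point}]
Let $\varrho$ be the density of $W$ on~$\cH_N$. By hypothesis there is $C_1$ such that $|\nabla\log\varrho|\le(2^jN)^{C_1}$ on $\{|M|\le2^{j+2}\}$ for all $j\ge0$. Take a smooth partition of unity $(\theta_j)_{j\ge0}$ with bounded gradients, where $\theta_0$ is supported in $\{|M|\le2\}$ and $\theta_j$ in $\{2^{j-1}\le|M|\le2^{j+1}\}$.

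Apply Lemma~\ref{L:dens} to $\theta_j\varrho$ with $\eta=(2^jN)^{-C_1}/(4k)$. We have $(\theta_j\varrho)^*\le C\varrho$, and for $j\ge1$ the left side vanishes when $|M|<2^{j-2}$. Every moment of $|W|$ is polynomially bounded in~$N$. Summing over $j$ and rescaling, we see that $\nu_{k,N}$ has a density $\tilde g_N\Delta^\beta$ with $\|\tilde g_N\|_\Lip\le N^{C_2}$, for some $C_2\ge1$.

Apply Lemma~\ref{L:LK} to $\tilde g_N-g_N$, with $s=1$, $M_0=CN^{-D_0}$ and $M_1=2N^{C_2}$. If $D_0$ is large enough, we get $\tilde g_N-g_N=O(N^{-1})$ on $[-R,R]^k$. The theorem follows from~\eqref{limit}.
\end{proof}

\section{Asymptotics for the Smallest Gaps}\label{S:gaps}

Proposition~\ref{P:lip} shows that a single constant governs both the smallest gaps and those just below the mean spacing. The latter can be compared with the Gaussian case by known methods.

\begin{proof}[Proof of Theorem~\ref{T:gap}]
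Put $r:=tN^{-1/(\beta+1)}$. Call a pair $i<j$ \emph{close} if $y_i\in NI$ and $y_j-y_i\le r$, and let $X_N$ be the number of close pairs. Fix $p\ge1$, and use Proposition~\ref{P:lip} with $\eps:=1/(40p+40)$, with $\kappa$ small and with $D_0$ large. By Lipschitz approximation from above and below, it applies with error $O(1/N)$ to the indicator of any subset of $\cI^k$ cut out by boundedly many strict or weak linear inequalities.

The factorial moment $\E(X_N)_p$ is the expected number of $p$-tuples of distinct close pairs. Such a tuple defines a graph on the indices that it involves. The expected number of tuples with a given graph is at most
\[
CN^\eps\prod_{\text{components}}Nr^{\,n-1+\beta n(n-1)/2}+O(1/N),
\]
where $n$ is the number of vertices in the component. A factor is $O(1)$ for $n=2$ and $O(1/N)$ for $n\ge3$. So only disjoint pairs contribute in the limit. Taking $p=2$ also shows that, with probability tending to $1$, every close pair has $j=i+1$. It therefore suffices to prove the Poisson limit for~$X_N$.

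Take $k=2p$. Where the $p$ differences $|x_{2a}-x_{2a-1}|$ are at most $1$, we have $g_N\Delta_*^\beta=\tilde g\prod_a|x_{2a}-x_{2a-1}|^\beta$ with $\|\tilde g\|_\Lip=O(N^\eps)$. Set
\[
\Gamma_N:=N^{-p}\int_{(NI)^p}\tilde g(x_1,x_1,\dots,x_p,x_p)\,dx .
\]
Since $N^\eps r\to0$, integrating over the $p$ differences gives
\begin{equation}\label{fact}
\E(X_N)_p=\Bigl(\frac{t^{\beta+1}}{\beta+1}\Bigr)^p\Gamma_N+o(1).
\end{equation}

Next we read off $\Gamma_N$ at the scale $\gam:=N^{-2\eps}$. Fix a smooth nonzero $f\ge0$ supported in $[0,1]$, put $f_x(y):=f((y-x)/\gam)$, and define
\[
\Theta(W):=\frac1N\int_{NI}\Tr f_x(Y)\,\Tr f_{x+2\gam}(Y)\,dx .
\]
In the expansion of $\Theta^p$, an eigenvalue index can be repeated only when two of the integration variables are within distance~$1$. Such terms contribute $O_\prec(1/N)$. Proposition~\ref{P:lip} applies to the other terms and gives
\begin{equation}\label{coarse}
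\E\,\Theta(W)^p=(c_f\gam^{\beta+2})^p\bigl(\Gamma_N+O(N^\eps\gam)\bigr)+O(N^{-1/2}),
\end{equation}
where $c_f:=\iint f(u)f(v)(2+v-u)^\beta\,du\,dv>0$.

We compare the left side with its Gaussian value, beginning with the continuity argument of~\cite{BY}. The function $F:=\Theta^p$ is an average of local statistics, and
\[
\frac{d}{du}\E F(W_u)=\frac12\sum_e\E\Bigl[\Bigl(\frac2\beta\,\partial_e^2F-w_e\,\partial_eF\Bigr)(W_u)\Bigr].
\]
Expand in $w_e$ and use Lemma~\ref{L:der}. An off-diagonal coordinate has mean $0$ and variance $2/\beta$, so it contributes $O_\prec(\tau^3)$. A diagonal coordinate contributes $O_\prec(\tau^2)$. Hence for $u=N^{-3/4}$,
\[
\E\,\Theta(W)^p-\E\,\Theta(W_u)^p\prec N^{-1/4}\gam^{-3}.
\]

Now use the coupling of Proposition~\ref{P:known}(c). We have
\[
\Theta=\frac1N\sum_{i:\,y_i\in NI}\ \sum_jF_0(y_j-y_i)+O_\prec(1/N),
\]
where $F_0$ is supported in $[0,1]$ and $\|F_0\|_\Lip=O(1)$. By rigidity, the ranges of $i$ for the two spectra differ in $O_\prec(1)$ indices, and only terms with $|j-i|\prec1$ contribute. So $\Theta(W_u)-\Theta(W^{\mathrm G})\prec N^{-1/4}$.

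Since $\gam^{-4p-3}\le N^{1/5}$, equation~\eqref{coarse} shows that the values of $\Gamma_N$ for $W$ and $W^{\mathrm G}$ differ by~$o(1)$. By~\eqref{fact}, so do the values of $\E(X_N)_p$. For $W^{\mathrm G}$, Proposition~\ref{P:known}(d) and the graph bound above show that $X_N$ has the stated Poisson limit and bounded moments of every order. Its factorial moments therefore converge to the Poisson ones. The same is then true for $W$, and the method of moments completes the proof.
\end{proof}

\begin{remark}
Some lower bound on the sides of the box is needed in Theorem~\ref{T:box}, since $\nu_{k,N}$ is atomic for discrete entries. In view of~\cite{CJMS}, we conjecture that $N^{-D}$ can be replaced by $e^{-c'N}$ for a small $c'>0$. We also expect that Theorem~\ref{T:gap} holds for the whole spectrum, with the integrals taken over $[-2,2]$. Neither statement is proved here.
\end{remark}

\end{document}
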